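\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\nab}{\nabla}
\newcommand{\pr}{\partial}
\newcommand{\co}[1]{\|#1\|_{\infty}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\title{Sharp regularity in time for the particle trajectories\\ of incompressible Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

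\begin{abstract}
We find the optimal time regularity of particle trajectories for periodic Euler flows with velocity in the H\"older--Zygmund space $C_*^\alpha$, for every $0<\alpha\le1$ and in every dimension. For $\alpha<1$, all trajectories belong to $C_*^{1/(1-\alpha)}$, including when $1/(1-\alpha)$ is an integer, and explicit solutions show that this class is exact. For $\alpha=1$, which covers bounded vorticity, all trajectories are Gevrey of order $2$. The order previously known was $3$, and we prove that $2$ cannot be lowered.

In particular, trajectories of Yudovich solutions need not be analytic, which answers a question recorded by Khesin, Misio{\l}ek and Shnirelman. We show that analyticity fails even for solutions of class $C^1$ in space and time.
\end{abstract}

\section{Introduction}

We study weak solutions of the incompressible Euler equations
\begin{equation}\label{eq:E}\tag{E}
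\pr_t v+\dv(v\otimes v)+\nab p=0,\qquad \dv v=0
\end{equation}
on $I\times\T^n$, where $I$ is an interval, $\T^n=(\R/2\pi\Z)^n$ and $n\ge2$. The velocity will always be continuous. A \emph{trajectory} is any solution of $\dot X(t)=v(t,X(t))$, lifted to $\R^n$. We do not assume that trajectories are unique.

Isett \cite{I23,I25} proved that if $v\in L_t^\infty C_x^\alpha$, $0<\alpha<1$, and $1/(1-\alpha)\notin\Z$, then every trajectory is of class $C^{1/(1-\alpha)}$. Our aim is to find the exact regularity over the whole range $0<\alpha\le1$.

We measure spatial regularity by the seminorm
\[
[f]_\alpha=\sup_{j\ge1}2^{\alpha j}\co{P_jf}
\]
of the space $C_*^\alpha$, where the $P_j$ are Littlewood--Paley projections. For $0<\alpha<1$ it is equivalent to the H\"older seminorm. For $\alpha=1$ it is the Zygmund seminorm, and $[v]_1\le C\co{\curl v}$ when $\dv v=0$. We write $\Delta_h^m$ for the $m$th forward difference in time with step $h>0$.

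\begin{thm}\label{thm:main}
Let $0<\alpha\le1$, let $v$ be a weak solution of \eqref{eq:E} with $M=\sup_t[v(t)]_\alpha<\infty$, and let $X$ be any trajectory of $v$.
\begin{enumerate}
\item[(i)] If $\alpha<1$, set $s=1/(1-\alpha)$ and $m=\lfloor s\rfloor+1$. Then
\[
|\Delta_h^mX(t)|\le C_{n,\alpha}(Mh)^s\qquad\text{whenever }[t,t+mh]\subset I.
\]
\item[(ii)] If $\alpha=1$, then $X$ is smooth and
\[
|X^{(m)}(t)|\le (C_nM)^m\,(m!)^2\qquad\text{for all } m\ge2 \text{ and } t\in I.
\]
\end{enumerate}
\end{thm}

Part (i) says that $X\in C_*^s$. This is the class $C^s$ when $s\notin\Z$. When $s\in\Z$, it means that $|\Delta_h^2X^{(s-1)}|\le Ch$. Part (ii) says that $X$ is Gevrey of order $2$. We will show that both parts are optimal.

\subsection{Background and Motivation}

For classical solutions of class $C^{1,\gamma}$, trajectories are smooth by the work of Chemin \cite{Che} and analytic by the work of Gamblin \cite{Gam} and Serfati \cite{Ser}. Later proofs of analyticity include \cite{Shn,FZ,CVW}. Below this regularity, two regimes have been studied.

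The first is the H\"older regime, which is motivated by turbulence. For $\alpha=1/3$, Isett's theorem gives the exponent $1/2$ for the Lagrangian velocity that was predicted by Landau and Lifshitz; see the survey \cite{Dri}. Chang \cite{Cha}, following \cite{I23,I25}, has obtained bounds for the Navier--Stokes equations that are uniform in the viscosity. At integer values of $s$, the estimate stated there is a log-Lipschitz bound for $X^{(s-1)}$, which is strictly weaker than the Zygmund bound in (i). For non-integer $s$, part (i) is Isett's theorem, and only the proof is new. We do not know of earlier examples that establish optimality throughout $0<\alpha<1$.

The second regime is the borderline one. For Yudovich's planar solutions with bounded vorticity \cite{Yud}, Gamblin \cite{Gam} proved that trajectories are Gevrey of order $3$, and Sueur \cite{Sue} extended this result to bounded domains with analytic boundary. Khesin, Misio{\l}ek and Shnirelman \cite[Section 6.1]{KMS} ask whether these trajectories are analytic. In general dimension, \cite{I23} gives $C^\infty$ trajectories for $C^1$ solutions and for solutions with bounded vorticity. Part (ii) gives Gevrey order $2$ in all of these classes on the torus.

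\subsection{Statement of Results}

The remaining theorems are lower bounds. We state them on $\T^2$. They transfer to $\T^n$ by taking solutions independent of the other variables. The first shows that part (i) is exact for every $\alpha$.

\begin{thm}\label{thm:holder}
Let $0<\alpha<1$ and $s=1/(1-\alpha)$. There is a weak solution $v\in L^\infty(\R;C^\alpha(\T^2))$ with a trajectory $X$ such that, for every $t_0\in\R$ and every polynomial $Q$,
\[
\limsup_{t\to t_0}\frac{|X(t)-Q(t)|}{|t-t_0|^s}>0 .
\]
In particular, if $s\in\Z$, then $X^{(s-1)}$ is nowhere differentiable, and so is not Lipschitz on any interval.
\end{thm}

The next theorem shows that part (ii) is exact, even for continuous vorticity. Let $\mathcal C$ be the Banach space of continuous real functions on $\T^2$ with mean zero. Each $\om_0\in\mathcal C$ is the initial vorticity of a unique global Yudovich solution with mean velocity zero.

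\begin{thm}\label{thm:yud}
Let $\ep_m$ be any positive sequence tending to $0$. For a residual set of pairs $(\om_0,a)\in\mathcal C\times\T^2$, the trajectory with $X(0)=a$ satisfies
\[
\limsup_{m\to\infty}\ \frac1{\ep_m}\left(\frac{|X^{(m)}(t)|}{(m!)^2}\right)^{1/m}=\infty\qquad\text{for every rational } t.
\]
In particular, the generic trajectory is not Gevrey of any order less than $2$ on any time interval.
\end{thm}

Theorem~\ref{thm:yud} relies on large velocity gradients, so one might still expect analyticity for Lipschitz solutions. This is also false.

\begin{thm}\label{thm:C1}
There is a solution $v\in C^1([-1,1]\times\T^2)$ of \eqref{eq:E} with a trajectory that is not real analytic on any subinterval.
\end{thm}

\subsection{Strategy of the Proof}

As in \cite{I23,I25}, we approximate a trajectory to within $2^{-K}$ during one turnover time of the eddies of size $2^{-K}$. Those papers use the flow of the mollified velocity. We use instead the \emph{classical Euler solution} with mollified data, a device borrowed from the gluing step in \cite{I18}. Its trajectories are given by the power series of Frisch and Zheligovsky \cite{FZ}, so all the required derivative bounds become statements at a fixed time. Our estimate \eqref{eq:holderxi} for the coefficients has the same form as Gamblin's estimate for advective derivatives, as quoted in \cite{Sue}. The gain is that it holds with $[v]_{1-\ep}$ in place of the H\"older norm. For bounded vorticity the former stays bounded as $\ep\to0$, while the latter can grow like $1/\ep$.

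Theorem~\ref{thm:holder} is proved with an explicit family of nested vortices. The idea of placing radial vortices where the ambient flow moves rigidly appears in work of Crouseilles and Faou \cite{CF}.

For Theorems~\ref{thm:yud} and \ref{thm:C1} we use that $X^{(m)}(0)$ is a polynomial in the initial vorticity. By Baire's theorem, a bound for each solution separately gives a bound for the derivative of this polynomial. We test that derivative on a plane wave, as in geometric optics \cite{FV}. The response has singularities at complex times that are determined by the deformation of the fluid around the particle. For Theorem~\ref{thm:yud} we use a logarithmically large strain, as in the example of Bahouri and Chemin \cite{BC}. For Theorem~\ref{thm:C1} we build a strain that is bounded but varies rapidly in time. It is accumulated over many separated scales, a mechanism familiar from work on ill-posedness \cite{BL,EM}.

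\subsection{Organization of the paper}

Section~\ref{sec:upper} contains the proof of Theorem~\ref{thm:main}. Sections~\ref{sec:holder}, \ref{sec:yud} and \ref{sec:C1} contain the proofs of Theorems~\ref{thm:holder}, \ref{thm:yud} and \ref{thm:C1}, respectively. Section~\ref{sec:end} describes what remains open.

\section{The upper bounds}\label{sec:upper}

\subsection{Notation}

Fix a smooth radial function $0\le\chi\le1$ that equals $1$ on $\{|q|\le1/2\}$ and is supported in $\{|q|<1\}$. Let $P_{\le j}$ be the Fourier multiplier with symbol $\chi(2^{-j}q)$, and let $P_j=P_{\le j}-P_{\le j-1}$ for $j\ge1$. Thus $P_{\le0}f$ is the mean of $f$. Put
\[
b_j(f)=2^j\co{P_jf},\qquad B_j(f)=\sum_{l=1}^jb_l(f),\qquad B(f)=\sum_{l=1}^\infty b_l(f),
\]
so that $\co{\nab P_{\le j}f}\le CB_j(f)$. Functions on $\T^n$ are identified with periodic functions on $\R^n$. Constants $C,c>0$ depend only on $n$ unless we say otherwise. Recall that the mean of a solution of \eqref{eq:E} is constant in time.

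\subsection{Taylor coefficients of the flow}

Let $u$ be a smooth solution with $u(t_0)=u_0$, and let $Y(t,a)$ be its flow, with $Y(t_0,a)=a$. Incompressibility and Cauchy's form of the vorticity equation read
\begin{equation}\label{eq:cauchy}
\det\nab Y=1,\qquad \sum_l d\dot Y^l\wedge dY^l=\sum_l du_0^l\wedge da^l .
\end{equation}
Write $\xi_m=\xi_m[u_0]=\pr_t^mY(t_0,\cdot)/m!$. Then $\xi_1=u_0$. For $m\ge2$ the field $\xi_m$ has mean zero, and \eqref{eq:cauchy} gives the recursion of \cite{FZ}:
\begin{equation}\label{eq:rec}
\begin{aligned}
\dv\xi_m&=-\sum_{r=2}^n\ \sum_{l_1<\dots<l_r}\ \sum_{m_1+\dots+m_r=m}\det\big(\pr_{l_i}\xi_{m_j}^{l_j}\big)_{i,j=1}^r,\\
\sum_l d\xi_m^l\wedge da^l&=-\sum_{\nu=1}^{m-1}\frac{\nu}{m}\sum_l d\xi_\nu^l\wedge d\xi_{m-\nu}^l .
\end{aligned}
\end{equation}
Here and below all $m_i\ge1$. The first right hand side has mean zero and the second is an exact form. Hence \eqref{eq:rec} determines $\xi_m$ uniquely for any smooth divergence free $u_0$. The map $u_0\mapsto\xi_m[u_0]$ is a homogeneous polynomial of degree $m$ that commutes with translations.

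We will use the following majorant principle. If nonnegative numbers satisfy $x_1\le A$ and
\[
x_m\le\sum_{r=2}^nD^{r-1}\sum_{m_1+\dots+m_r=m}x_{m_1}\cdots x_{m_r}\qquad(2\le m\le N),
\]
then
\begin{equation}\label{eq:maj}
x_m\le (CD)^{m-1}A^m\qquad(m\le N).
\end{equation}
Indeed, $x_m/(D^{m-1}A^m)$ is at most the $m$th Taylor coefficient of the analytic function defined by $x=t+x^2+\dots+x^n$ and $x(0)=0$.

\begin{lem}\label{lem:xi}
Let $u_0$ be smooth and divergence free. Then for all $m\ge1$,
\begin{equation}\label{eq:Bxi}
B(\xi_m)\le (CB(u_0))^m.
\end{equation}
If $0<\ep<1/m$, then
\begin{equation}\label{eq:holderxi}
[\xi_m]_{1-m\ep}\le\Big(\frac{C}{\ep(1-m\ep)}\Big)^{m-1}[u_0]_{1-\ep}^m .
\end{equation}
\end{lem}

\begin{proof}
For smooth scalar functions $f_1,\dots,f_r$ with $2\le r\le n$, we claim that
\begin{equation}\label{eq:jac}
\co{P_j(df_1\wedge\dots\wedge df_r)}\le C\sum_{l\ge j-C}2^{j-l}\sum_{i=1}^r b_l(f_i)\prod_{i'\ne i}B_l(f_{i'}).
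\end{equation}
By telescoping, $df_1\wedge\dots\wedge df_r$ is the sum over $l\ge1$ and $1\le i\le r$ of
\[
dP_{\le l}f_1\wedge\dots\wedge dP_{\le l}f_{i-1}\wedge dP_lf_i\wedge dP_{\le l-1}f_{i+1}\wedge\dots\wedge dP_{\le l-1}f_r .
\]
This term has spectrum in $\{|q|\le n2^l\}$, so $P_j$ annihilates it unless $l\ge j-C$. It also equals $\pm d(P_lf_i\cdot\Theta)$, where $\Theta$ is the product of the other factors. Since $P_jd$ has norm at most $C2^j$ on $L^\infty$, the claim follows.

We have $b_j(\xi_m)\le C\co{P_j\dv\xi_m}+C\co{P_j\curl\xi_m}$. Therefore \eqref{eq:rec} and \eqref{eq:jac} give
\begin{equation}\label{eq:bj}
b_j(\xi_m)\le C\sum_{r=2}^n\ \sum_{m_1+\dots+m_r=m}\ \sum_{l\ge j-C}2^{j-l}\,b_l(\xi_{m_1})B_l(\xi_{m_2})\cdots B_l(\xi_{m_r}).
\end{equation}
Summing in $j$ and applying \eqref{eq:maj} proves \eqref{eq:Bxi}.

For \eqref{eq:holderxi}, put $x_\nu=[\xi_\nu]_{1-\nu\ep}$ for $\nu\le m$. Then $b_l(\xi_\nu)\le 2^{\nu\ep l}x_\nu$ and $B_l(\xi_\nu)\le C\ep^{-1}2^{\nu\ep l}x_\nu$. Also
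\[
\sum_{l\ge j-C}2^{j-l}2^{\nu\ep l}\le \frac{C}{1-m\ep}\,2^{\nu\ep j}.
\]
By \eqref{eq:bj}, we may apply \eqref{eq:maj} with $D=C/(\ep(1-m\ep))$.
\end{proof}

Part (i) requires a bound for $\xi_m$ just beyond the range of \eqref{eq:holderxi}. We obtain it from the double divergence structure of the pressure.

\begin{lem}\label{lem:top}
Let $m\ge2$ and $0<\ep_2<1/m<\ep_1<1/(m-1)$. For every integer $K\ge1$,
\[
\co{\xi_m[u_0]}\le C_{n,m,\ep_1,\ep_2}\sum_{i=1,2}2^{(m\ep_i-1)K}[u_0]_{1-\ep_i}^m .
\]
\end{lem}

\begin{proof}
Let $u$ be the local smooth solution with data $u_0$. Then $\ddot Y=-\sum_jP_j\nab p(t,Y)$, and the series converges with all derivatives. For any constant vector $w$, incompressibility gives
\[
-P_j\nab p=P_j\nab\Delta^{-1}\dv\dv\big((u-w)\otimes(u-w)\big).
\]
The operator on the right has kernel $\Gamma_j(x)=2^{(n+1)j}\Gamma(2^jx)$, where $\Gamma$ is a Schwartz function. Take $w=\dot Y(t,a)$ and change variables by the flow. With $Z=Y(t,a)-Y(t,a')$, we get
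\[
-P_j\nab p(t,Y(t,a))=\int_{\R^n}\Gamma_j(Z)\,(\dot Z\otimes\dot Z)\,da' .
\]
Differentiate $m-2$ times at $t=t_0$. The result is a linear combination of terms
\[
\int_{\R^n}\nab^r\Gamma_j(a-a')\bigotimes_{i=1}^{r+2}\big(\xi_{m_i}(a)-\xi_{m_i}(a')\big)\,da',\qquad m_1+\dots+m_{r+2}=m .
\]
Every $m_i$ is at most $m-1$. So for $\ep\in\{\ep_1,\ep_2\}$, estimate \eqref{eq:holderxi} bounds each term by a constant times
\[
[u_0]_{1-\ep}^m\int_{\R^n}|\nab^r\Gamma_j(x)|\,|x|^{r+2-m\ep}\,dx\lesssim 2^{(m\ep-1)j}[u_0]_{1-\ep}^m .
\]
Sum over $j$, using $\ep_1$ for $j\le K$ and $\ep_2$ for $j>K$.
\end{proof}

\subsection{Comparison with a classical solution}

\begin{prop}\label{prop:shadow}
Let $v$ be a continuous weak solution, let $t_0\in I$ and $K\ge1$, and suppose that
\[
\sup_t\sum_{j\ge1}\min\{2^j,2^K\}\co{P_jv(t)}\le\La .
\]
There is a smooth solution $u$ on $\{|t-t_0|\le c/\La\}$ with $u(t_0)=P_{\le K}v(t_0)$ and $\co{\nab u}\le C\La$. Its flow is
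\begin{equation}\label{eq:series}
Y(t,a)=a+\sum_{m\ge1}(t-t_0)^m\xi_m(a),\qquad \co{\xi_m}\le(C\La)^m\quad(m\ge2).
\end{equation}
For $t\in I$ with $|t-t_0|\le c/\La$, and for every trajectory $X$ of $v$,
\begin{equation}\label{eq:shadow}
\co{v(t)-u(t)}\le C\La2^{-K},\qquad |X(t)-Y(t,X(t_0))|\le C2^{-K}.
\end{equation}
\end{prop}

\begin{proof}
Let $u_0=P_{\le K}v(t_0)$, so that $B(u_0)\le C\La$. By \eqref{eq:Bxi}, $B(\xi_m)\le(C\La)^m$. Moreover, $\xi_m$ has spectrum in $\{|q|\le m2^K\}$. Hence the series \eqref{eq:series} converges in $C^\infty$ for $|t-t_0|\le c/\La$, with $|\nab Y-\mathrm{Id}|\le1/2$ and $|\nab\dot Y|\le C\La$. Its sum satisfies \eqref{eq:cauchy}. Thus $u=\dot Y\circ Y^{-1}$ is divergence free and $\co{\nab u}\le C\La$. The field $\pr_tu+u\cdot\nab u=\ddot Y\circ Y^{-1}$ is curl free and has mean zero, so it is a gradient, and $u$ solves \eqref{eq:E}.

Put $w=v-u$ and $\delta=\La2^{-K}$. Then $w$ has mean zero and $\sum_{j>K}\co{P_jw}\le C\delta$. Define
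\[
E(t)=\delta+\max_{j\le K}2^{(K-j)/2}\co{P_jw(t)} .
\]
We have $\co{w}\le CE$. Also $E(t_0)\le C\delta$, because $P_jw(t_0)=0$ for $j<K$.

Let $\mathbb P$ be the Leray projection. The operator $T_j=P_j\mathbb P\dv$ has kernel $G_j(x)=2^{(n+1)j}G(2^jx)$, where $G$ is a Schwartz function. For a constant vector $w_0$ we have $T_j(w_0\otimes w+w\otimes w_0)=w_0\cdot\nab P_jw$. Taking $w_0=u(x)$ gives
\[
(\pr_t+u\cdot\nab)P_jw=-R_jw-T_j(w\otimes w),
\]
where
\[
R_jf(x)=\int_{\R^n} G_j(x-y)\big[(u(y)-u(x))\otimes f(y)+f(y)\otimes(u(y)-u(x))\big]dy .
\]
The Lipschitz bound for $u$ gives $\co{R_jf}\le C\La\co f$. After an integration by parts, it also gives $\co{R_j\pr_if}\le C\La2^j\co f$. Since $P_lw=\sum_i\pr_i(\pr_i\Delta^{-1}P_lw)$, it follows for $j\le K$ that
\[
\co{R_jw}\le C\La\sum_l\min\{1,2^{j-l}\}\co{P_lw}\le C\La\,2^{(j-K)/2}E .
\]
In addition, $\co{T_j(w\otimes w)}\le C2^jE^2\le C\La\,2^{(j-K)/2}E^2/\delta$. Integrating along the flow of $u$, we obtain
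\[
E(t)\le C\delta+C\La\Big|\int_{t_0}^t\big(E+E^2/\delta\big)\,d\tau\Big| .
\]
As $E$ is continuous, it stays below $2C\delta$ for $|t-t_0|\le c/\La$, once $c$ is small enough. This proves the first bound in \eqref{eq:shadow}. The second follows from $|\dot X-\dot Y|\le C\delta+C\La|X-Y|$ and Gronwall's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume $M>0$. Write $Y(t)=Y(t,X(t_0))$.

\paragraph{Part (i).} Constants may now depend on $\alpha$. Proposition~\ref{prop:shadow} applies with $\La=CM2^{K/s}$. Given $[t_0,t_0+mh]\subset I$, let $K\ge1$ be the largest integer with $mh\le c/\La$. If there is no such integer, then $Mh\ge c$. In that case, since $\dot X$ differs from the constant mean of $v$ by at most $CM$, we have $|\Delta_h^mX|\le CMh\le C(Mh)^s$. Otherwise $2^{-K}$ is comparable to $(Mh)^s$.

Let $t\in[t_0,t_0+mh]$. For $j\le K$, \eqref{eq:shadow} gives $\co{P_ju(t)}\le CM2^{-\alpha j}$. For $j>K$ we have $\co{P_ju(t)}\le C\La2^{-j}$. Hence
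\[
[u(t)]_{1-\ep}\le CM2^{(1/s-\ep)K}\qquad(0<\ep\le1/s).
\]
Since $m-1\le s<m$, we can apply Lemma~\ref{lem:top} to $u(t)$ with $\ep_2<1/m<\ep_1<1/s$. This yields
\[
|Y^{(m)}(t)|\le m!\,\co{\xi_m[u(t)]}\le CM^m2^{(m/s-1)K}\le C2^{-K}h^{-m}.
\]
Together with \eqref{eq:shadow}, this gives $|\Delta_h^mX(t_0)|\le C2^{-K}\le C(Mh)^s$.

\paragraph{Part (ii).} Proposition~\ref{prop:shadow} applies with $\La=M(K+1)$. Fix $m\ge2$ and put $\ep=1/(2m)$. We have $[P_{\le K}v(t_0)]_{1-\ep}\le CM$, so \eqref{eq:holderxi} gives
\[
\co{\xi_m}\le C[\xi_m]_{1/2}\le (CmM)^m,
\]
uniformly in $K$. For small $h$, take $K=\lceil(m+1)\log_2(1/h)\rceil$. Then $h\La\to0$ as $h\to0$. By \eqref{eq:series} and \eqref{eq:shadow},
\[
|\Delta_h^mX(t_0)|\le m!\,h^m\co{\xi_m}+C_m(h\La)^{m+1}+C_m2^{-K}\le m!\,(CmM)^mh^m+o(h^m),
\]
uniformly in $t_0$. So the distribution $X^{(m)}$ is a function bounded by $m!\,(CmM)^m$. Since $m$ is arbitrary and $m^m\le e^mm!$, the proof is complete. \qed

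\section{Sharpness in the H\"older range}\label{sec:holder}

We prove Theorem~\ref{thm:holder}. Identify $\R^2$ with $\C$. Let $\Omega=4^{1/s}$, and set $\Omega_0=0$ and $\Omega_j=\Omega^j$ for $j\ge1$. Define $c_1=0$ and
\[
c_{j+1}(t)=c_j(t)+4^{-j-1}e^{i\Omega_jt},\qquad
v_j(t,z)=i(\Omega_j-\Omega_{j-1})\,\chi\big(4^j(z-c_j)\big)\,(z-c_j).
\]
Put $V_N=\sum_{j=1}^Nv_j$ and $D_j=\{|z-c_j|\le4^{-j}/2\}$. Each $v_j$ is divergence free, has mean zero, and is supported in $\{|z|\le1/4\}$. We regard it as a field on $\T^2$. The support of $v_{j+1}$ lies in the interior of $D_j$. By induction on $j$,
\begin{equation}\label{eq:rigid}
V_{j-1}=\dot c_j+i\Omega_{j-1}(z-c_j)\ \text{ on }\operatorname{supp}v_j,\qquad
V_j=\dot c_j+i\Omega_j(z-c_j)\ \text{ on }D_j .
\end{equation}
The inductive step uses only $\dot c_{j+1}=\dot c_j+i\Omega_j(c_{j+1}-c_j)$.

The vorticity $\om_j=\curl v_j$ is a fixed radial function of $z-c_j$, and it is constant on $D_j$. On the support of $\nab\om_j$ we have $V_N=V_j$ for $N\ge j$. By \eqref{eq:rigid}, $V_j-\dot c_j$ is tangent there to the circles about $c_j$. Hence $(\pr_t+V_N\cdot\nab)\om_j=0$ for $j\le N$. Thus $V_N$ satisfies the vorticity equation. It has mean zero, so it solves \eqref{eq:E}.

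We have $\co{v_j}\le C4^{-\alpha j}$ and $\co{\nab v_j}\le C4^{(1-\alpha)j}$. Therefore $V_N$ converges uniformly to a weak solution $v\in L_t^\infty C_x^\alpha$. Passing to the limit in $\dot c_N=V_N(t,c_N)$ shows that
\[
X(t)=\lim_{N\to\infty} c_N(t)=\frac14\sum_{j\ge1}\Omega^{-js}e^{i\Omega^jt}
\]
is a trajectory of $v$.

This is a Weierstrass function, and we finish with the usual argument. Choose a Schwartz function $\phi$ such that $\tau\mapsto\int\phi(t)e^{i\tau t}dt$ is supported in $(\Omega^{-1},\Omega)$ and equals $1$ at $\tau=1$. For any polynomial $Q$,
\[
\Big|\int (X-Q)(t_0+\Omega^{-j}t)\,\phi(t)\,dt\Big|=\tfrac14\Omega^{-js}.
\]
If $X-Q=o(|t-t_0|^s)$, the left side would be $o(\Omega^{-js})$ by dominated convergence, a contradiction. Finally, if $s\in\Z$ and $X^{(s-1)}$ were differentiable at $t_0$, Taylor's theorem would provide such a $Q$. \qed

\section{Sharpness for bounded vorticity}\label{sec:yud}

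From now on $n=2$, all velocities have mean zero, and $\xi_m[\om]$ denotes the coefficient belonging to the velocity with vorticity $\om$. We write $\xi_m'[\om]\eta$ for its derivative in the direction $\eta$, extended complex linearly in $\eta$.

We use the following standard facts about the planar equations \cite{Yud,MB,DL}. The vorticity is transported by the flow. The flow and its inverse depend continuously on $\om_0\in\mathcal C$, uniformly on compact time intervals. Smooth data give global smooth solutions, and $C^1$ bounds for the vorticity persist on compact time intervals. In particular, if smooth initial vorticities converge in $C^1$, then the velocities converge in $C_tC_x^1$.

We also use two classical inequalities for a polynomial $Q$ of degree at most $m$ with coefficient $Q_m$ of $\la^m$, due to Markov and Chebyshev:
\begin{equation}\label{eq:poly}
r|Q'(0)|\le m^2\max_{-r\le\la\le r}|Q(\la)|,\qquad (r/2)^m|Q_m|\le\max_{-r\le\la\le r}|Q(\la)|.
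\end{equation}

\subsection{The response to a plane wave}

Consider a smooth solution and a trajectory with $X(t_0)=a$. Let $F(t)=\nab Y(t,a)$ and $A(t)=\nab v(t,X(t))$. In complex notation,
\[
F(t)z=f(t)z+g(t)\bar z,\qquad A(t)z=\tfrac i2\om(t_0,a)z+S(t)\bar z .
\]
We call $S$ the \emph{strain} and put $\beta=g/f$. From $\dot F=AF$ and $|f|^2-|g|^2=\det F=1$ we get
\begin{equation}\label{eq:beta}
\dot\beta=S/f^2,\qquad f(t_0)=1,\qquad\beta(t_0)=0.
\end{equation}
For a unit vector $e$, the function $|Fe|^{-2}$ is a Poisson kernel:
\begin{equation}\label{eq:poisson}
|Fe|^{-2}=\frac{1-|\beta|^2}{|1+\beta\bar e^2|^2}=1+\sum_{j\ge1}\Big((-\beta\bar e^2)^j+(-\bar\beta e^2)^j\Big).
\end{equation}
Define vectors $\sigma_m(e)\in\R^2$ as the Taylor coefficients of
\[
\sigma(t,e)=F(t)e\int_{t_0}^t|F(\tau)e|^{-2}d\tau=\sum_{m\ge1}\sigma_m(e)(t-t_0)^m .
\]
By \eqref{eq:beta} and \eqref{eq:poisson}, $\sigma_m$ is a trigonometric polynomial of degree at most $2m-1$ in $\arg e$. When it is viewed as a complex number, its coefficient of $e^{2m-1}$ is $(-\overline{S(t_0)})^{m-1}/m$. Hence
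\begin{equation}\label{eq:sigmalow}
\max_e|\sigma_m(e)|\ge |S(t_0)|^{m-1}/m .
\end{equation}
The directions of the lattice vectors with $R\le|k|\le2R$ are $C/R$-dense in the circle. So by Bernstein's inequality, for every $R\ge Cm$ there is $k\in\Z^2$ with
\begin{equation}\label{eq:net}
R\le|k|\le2R,\qquad |\sigma_m(k^\perp/|k|)|\ge\tfrac12\max_e|\sigma_m(e)|,
\end{equation}
where $k^\perp=(-k_2,k_1)$.

\begin{lem}\label{lem:symbol}
Suppose that $\om=\om(t_0)$ has spectrum in $\{|q|\le N\}$ and that $\sum_q|\hat\om(q)|\le W$, with $N,W\ge1$. For each $m\ge1$ and each unit vector $\theta$, there is a $\C^2$-valued function $H$, holomorphic on $\{|\kappa|\le1/(4mN)\}$, such that
\[
|H|\le(C_1W)^m,\qquad H(0)=\sigma_m(\theta^\perp),\qquad
H(1/|k|)=i|k|e^{-ik\cdot a}\,\big(\xi_m'[\om]e^{ik\cdot x}\big)(a)
\]
for all $k\in\Z^2$ with $k/|k|=\theta$ and $|k|\ge4mN$. The constant $C_1$ is absolute.
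\end{lem}

\begin{proof}
Take $t_0=0$, denote the label by $x$, and work with formal power series in $t$. Write $y\wedge y'=y_1y_2'-y_2y_1'$. Equations \eqref{eq:cauchy} become
\[
\nab Y^1\wedge\nab Y^2=1,\qquad \sum_l\nab\dot Y^l\wedge\nab Y^l=\om .
\]
Linearize them in the direction $e^{ik\cdot x}$. Write the variation of $Y$ as $-i\kappa e^{ik\cdot x}\psi$, where $\kappa=1/|k|$ and $\psi=\sum_{\nu\ge1}\psi_\nu t^\nu$. With $\mathcal D=\theta-i\kappa\nab$, we obtain
\begin{equation}\label{eq:lin}
\mathcal D\psi^1\wedge\nab Y^2+\nab Y^1\wedge\mathcal D\psi^2=0,\qquad
\sum_l\big(\mathcal D\dot\psi^l\wedge\nab Y^l+\nab\dot Y^l\wedge\mathcal D\psi^l\big)=1 .
\end{equation}
These equations say that $\mathcal D\cdot\psi_1=0$ and $\mathcal D\wedge\psi_1=1$. For $\nu\ge2$, they express $\mathcal D\cdot\psi_\nu$ and $\mathcal D\wedge\psi_\nu$ as sums over $\nu'<\nu$ of products $(\mathcal D\psi_{\nu'})(\nab\xi_{\nu-\nu'})$, with coefficients of modulus at most $1$.

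We solve this recursion for complex $\kappa$ with $|\kappa|\le1/(4mN)$ and for $\nu\le m$. Inductively, $\psi_\nu$ has spectrum in $\{|q|\le(\nu-1)N\}$. On these modes $\mathcal D$ acts as $\theta+\kappa q$, and $|\kappa q|\le1/4$. The linear system for $\hat\psi_\nu(q)$ has determinant $(\theta+\kappa q)\cdot(\theta+\kappa q)$, which has modulus at least $1/4$. Thus $\psi_\nu$ is uniquely determined and is holomorphic in $\kappa$.

Let $\|\cdot\|$ denote the sum of the moduli of the Fourier coefficients. This is an algebra norm, so \eqref{eq:rec} and \eqref{eq:maj} give $\|\nab\xi_\nu\|\le(CW)^\nu$. Therefore $\|\psi_1\|\le C$ and
\[
\|\psi_\nu\|\le C\sum_{\nu'<\nu}\|\psi_{\nu'}\|(CW)^{\nu-\nu'},
\]
which implies $\|\psi_m\|\le(C_1W)^m$. Set $H(\kappa)=\psi_m(a)$. When $\kappa=1/|k|$, the functions $e^{ik\cdot x}\psi_\nu$ have mean zero, so they give the actual variations of the $\xi_\nu$.

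When $\kappa=0$, the system \eqref{eq:lin} is pointwise in $x$. With $y=F\theta^\perp$, it reads $\psi\wedge y=0$ and $\dot\psi\cdot y-\dot y\cdot\psi=1$. Its solution is $\psi=y\int_0^t|y|^{-2}d\tau=\sigma(t,\theta^\perp)$.
\end{proof}

\begin{prop}\label{prop:large}
For every large $m$ there is a real trigonometric polynomial $\eta_m$ of mean zero with $\co{\eta_m}\le1$ and $|\xi_m[\eta_m](0)|\ge(cm)^m$.
\end{prop}

\begin{proof}
Let $\om_*=\sum_{q\ne0}q_1q_2|q|^{-4}e^{iq\cdot x}$. Up to a constant factor, this is $\pr_1\pr_2$ of the periodic Green's function of $\Delta^2$. It is smooth away from $0$. Near $0$ it differs by a smooth function from a multiple of $\pr_1\pr_2(|x|^2\log|x|)=2x_1x_2/|x|^2$. Hence $\om_*$ is bounded.

Take $\om=P_{\le m}\om_*$ and $a=0$. Then $\co\om\le C$, and Lemma~\ref{lem:symbol} applies with $N=2^m$ and $W=Cm$. The strain satisfies
\[
|S(t_0)|\ge|\pr_1v^1(t_0,0)|=\sum_{q\ne0}\frac{q_1^2q_2^2}{|q|^6}\chi(2^{-m}q)\ge cm .
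\]
Choose $k$ as in \eqref{eq:net} with $R=C_2^m$, and let $\theta=k/|k|$. By \eqref{eq:sigmalow}, $|H(0)|\ge(cm)^{m-1}/(2m)$. By the Schwarz lemma,
\[
|H(1/|k|)-H(0)|\le C(C_1W)^m\,m2^m\,C_2^{-m}\le\tfrac12|H(0)|,
\]
provided the absolute constant $C_2$ is large. Since $|k|\le2C_2^m$, we conclude after decreasing $c$ that $|(\xi_m'[\om]\eta)(0)|\ge(cm)^m$ for $\eta=\cos(k\cdot x)$ or $\eta=\sin(k\cdot x)$.

By the first inequality in \eqref{eq:poly}, there is $\la\in[-1,1]$ with $|\xi_m[\om+\la\eta](0)|\ge(cm)^m/m^2$. Take $\eta_m=(\om+\la\eta)/(C+1)$ and use homogeneity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:yud}}

For $t$ rational and $L$ a positive integer, let
\[
\mathcal Z_{t,L}=\big\{(\om_0,a):\ |X^{(m)}(t)|\le(L\ep_m)^m(m!)^2\ \text{ for all }m\ge2\big\}.
\]
The trajectory depends continuously on $(\om_0,a)$, and all its derivatives are locally uniformly bounded by Theorem~\ref{thm:main}(ii). Hence each $X^{(m)}(t)$ depends continuously on $(\om_0,a)$, and $\mathcal Z_{t,L}$ is closed. It suffices to show that this set has empty interior. The map $(\om_0,a)\mapsto(\om(t),X(t))$ is a homeomorphism of $\mathcal C\times\T^2$, so we may assume $t=0$.

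Suppose that $\mathcal Z_{0,L}$ has an interior point. Then there are a smooth $\om$, a point $a$ and $r>0$ such that
\[
\big(\om+\la\eta_m(\cdot-a),\,a\big)\in\mathcal Z_{0,L}\qquad\text{for all }|\la|\le r\text{ and all large }m.
\]
For these data, $X^{(m)}(0)/m!$ is a polynomial in $\la$ whose coefficient of $\la^m$ is $\xi_m[\eta_m](0)$. The second inequality in \eqref{eq:poly} and Proposition~\ref{prop:large} give
\[
(crm/2)^m\le(L\ep_m)^mm!\le(L\ep_mm)^m .
\]
This is false for large $m$, which proves the first assertion. The second follows by taking $\ep_m=1/\log(m+1)$. \qed

\section{Failure of analyticity for $C^1$ solutions}\label{sec:C1}

We work on $I=[-T,T]$. A \emph{smooth pair} $(v,X)$ consists of a smooth solution on $I\times\T^2$ and one of its trajectories. The distance between two pairs is the largest of $\co{v-\tilde v}$, $\co{\nab v-\nab\tilde v}$ and $\co{X-\tilde X}$. These norms are taken over all times, and matrices carry the operator norm.

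The stationary solution $v_*=(\sin x_1\cos x_2,-\cos x_1\sin x_2)$ has the trajectory $X=0$, along which $S=1$. Let $\mathcal U$ be the set of smooth pairs at distance less than $\ep_0$ from $(v_*,0)$. By \eqref{eq:beta}, we can fix $\ep_0$ and $T\le1/4$ so small that
\[
|f-1|\le\tfrac1{10},\qquad|\dot\beta-1|\le\tfrac1{10}
\]
on $I$, for every pair in $\mathcal U$ and every base time $t_0\in I$. It follows that
\begin{equation}\label{eq:cone}
\beta(t)\in\Sigma:=\big\{w\in\C:\ |w|\le1,\ |\Im w|\le\tfrac12|\Re w|\big\},\qquad|\beta(t)|\ge\tfrac12|t-t_0| .
\end{equation}

We show first that a uniform analytic bound for the trajectories makes the strains equicontinuous at $t_0$. We then show that the strains are not equicontinuous on any ball.

\subsection{Analyticity controls the strain}

\begin{lem}\label{lem:equi}
Let $\mathcal B\subset\mathcal U$ be open in the space of smooth pairs, and let $L\ge1$. Suppose that $|X^{(m)}(t_0)|\le m!\,L^m$ for all $m\ge1$ and all pairs in $\mathcal B$. Then every pair in $\mathcal B$ satisfies
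\[
|S(t)-S(t_0)|\le CL^2|t-t_0|\qquad\text{for } t\in I,\ |t-t_0|\le1/(14L),
\]
with an absolute constant $C$.
\end{lem}

\begin{proof}
By approximation, we may assume that $\om=\om(t_0)$ is a trigonometric polynomial. Let $a=X(t_0)$, and let $N,W$ be as in Lemma~\ref{lem:symbol}. We write $C_*$ for constants that may depend on the pair, on $L$ and on $\mathcal B$, but not on $m$.

Since $\mathcal B$ is open, $|\xi_m[\om+\eta](a)|\le L^m$ for every real smooth $\eta$ of mean zero that is small enough in $C^1$. By \eqref{eq:poly},
\begin{equation}\label{eq:markov}
|(\xi_m'[\om]\eta)(a)|\le C_*m^2L^m\|\eta\|_{C^1}
\end{equation}
for all smooth $\eta$ of mean zero. Taking $\eta=\pr_i\om$ and using translation invariance gives $|\nab\xi_m(a)|\le C_*m^2L^m$. Thus $F$ extends holomorphically to $\{|t-t_0|<1/L\}$, with determinant $1$.

Next we bound $\sigma_m$. Fix an integer $d$ with $2^d>C_1W$. Choose numbers $\gamma_1,\dots,\gamma_d$ such that $\sum_j\gamma_jQ(1/j)=Q(0)$ for all polynomials $Q$ of degree less than $d$. For large $m$, choose $k$ as in \eqref{eq:net} with $R=2^m$, and let $H$ be the function of Lemma~\ref{lem:symbol} for $\theta=k/|k|$. Applying \eqref{eq:markov} with $\eta=e^{ijk\cdot x}$ gives
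\[
\big|H\big(1/(j|k|)\big)\big|\le C_*m^2(4L)^m\qquad(1\le j\le d).
\]
At these points, $H$ differs from its Taylor polynomial of degree $d-1$ by at most
\[
2(C_1W)^m\big(4mN2^{-m}\big)^d\le C_* .
\]
Therefore $|H(0)|\le C_*m^2(4L)^m$. By \eqref{eq:net}, $\max_e|\sigma_m(e)|\le C_*(5L)^m$. After enlarging $C_*$, this holds for all $m$.

It follows that $|Fe|^{-2}=\pr_t\big(e\cdot F^{-1}\sigma(t,e)\big)$ extends holomorphically to the disc $D=\{|t-t_0|<1/(7L)\}$, with a bound $C_*$ that is uniform in $e$. Take Fourier coefficients in $\arg e$ and use \eqref{eq:poisson}. We find that $\beta$ extends holomorphically to $D$ and that $|\beta^j|\le C_*$ on $D$ for every $j$. Hence
\[
|\beta|\le1\quad\text{on }D .
\]
This bound no longer depends on the pair.

The function $F$ is real analytic on $I$, by \eqref{eq:Bxi} applied at each time. So the extension agrees with $\beta$ on $D\cap I$. Cauchy's estimate gives $|\ddot\beta|\le CL^2$ for $|t-t_0|\le1/(14L)$. Finally, $S=f^2\dot\beta$, and $f$, $\dot f$ and $\dot\beta$ are bounded uniformly on $\mathcal U$. The lemma follows.
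\end{proof}

\subsection{Adjusting the strain with a small vortex}

\begin{lem}\label{lem:blob}
For every complex polynomial $G$ there are constants $C_G,\la_G>0$ with the following property. Given $(v,X)\in\mathcal U$, $t_0\in I$, $0<\la\le\la_G$ and $\rho>0$, there is a smooth pair $(\tilde v,\tilde X)$ such that, for all $t\in I$:
\begin{enumerate}
\item[(a)] $|\tilde v-v|\le\rho$ and $|\tilde X-X|\le\rho$;
\item[(b)] $|\nab\tilde v-\nab v|\le C_G\la$ everywhere, and $|\nab\tilde v-\nab v|\le\rho$ where $|x-X(t)|\ge\rho$;
\item[(c)] $\tilde A-A$ is within $C_G\la^2$ of the map $z\mapsto\la\,\overline{f^{-2}G(\beta)}\,\bar z$.
\end{enumerate}
Here $f$ and $\beta$ belong to $(v,X)$, with base time $t_0$.
\end{lem}

\begin{proof}
Fix a real $\varrho\in C_c^\infty(1,2)$ with $\int\varrho(r)\,dr/r=1$, and consider a finite sum
\[
\eta(re^{i\phi})=\varrho(r)\Re\sum_{j\ge0}\gamma_je^{i(2j+2)\phi}.
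\]
This function has mean zero. Expanding in powers of $w$ and integrating with respect to area, we find for $|w|<1$ that
\begin{equation}\label{eq:G}
\frac{i}{2\pi}\int\frac{\eta(z)\,dz}{(z+w\bar z)^2}=\frac i2\sum_{j\ge0}(j+1)\gamma_j(-w)^j .
\end{equation}
Choose the $\gamma_j$ so that the right side equals $G(w)$.

Let $a=X(t_0)$, $\om=\om(t_0)$ and $\eta_\delta(x)=\eta((x-a)/\delta)$. Let $\tilde v$ be the solution with vorticity $\om+\la\eta_\delta$ at time $t_0$, and let $\tilde X(t_0)=a$. Denote the two flows from time $t_0$ by $Y$ and $\tilde Y$. Below, $o(1)$ refers to the limit $\delta\to0$ with the pair and $\la$ fixed, and it is uniform in $t$.

The energy inequality for $\tilde v-v$ gives $\|\tilde v-v\|_{L^2}=o(1)$. The vorticities are bounded uniformly in $\delta$, so $\co{\tilde v-v}=o(1)$ as well. As $v$ is Lipschitz, $\tilde Y\to Y$ and $\tilde Y^{-1}\to Y^{-1}$ uniformly. This gives (a).

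Write $\tilde v-v=w_1+\la w_2$, where
\[
\curl w_1=\om\circ\tilde Y^{-1}-\om\circ Y^{-1},\qquad\curl w_2=\eta_\delta\circ\tilde Y^{-1}.
\]
Consider any time interval containing $t_0$ on which $\co{\nab\tilde v-\nab v}\le1$. On this interval $\tilde Y$ is bi-Lipschitz with an absolute constant. Thus $\curl w_1$ is bounded in the Lipschitz norm and tends to zero uniformly. By interpolation and Schauder's estimate, $\co{\nab w_1}=o(1)$.

The function $\curl w_2$ is supported in $\{\delta/C\le|x-\tilde X(t)|\le C\delta\}$. It is bounded by $C_G$ and has Lipschitz constant at most $C_G/\delta$. The Biot--Savart law therefore gives
\[
|\nab w_2(t,x)|\le C_G\min\big\{1,\ \delta^2/|x-\tilde X(t)|^2\big\}.
\]
Hence $\co{\nab\tilde v-\nab v}\le C_G\la+o(1)$. If $\la_G$ and then $\delta$ are small, a continuity argument shows that these bounds hold on all of $I$. This proves (b).

For (c), note that $\tilde A-A=\la\nab w_2(t,\tilde X)+o(1)$. Near $\tilde X$, the field $w_2$ is free of curl and divergence. So $\nab w_2(t,\tilde X)$ has the form $z\mapsto S_2\bar z$. The periodic Biot--Savart kernel differs from the planar one by a smooth function near the origin, and therefore
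\[
\overline{S_2}=\frac i{2\pi}\int\frac{\eta(z)\,dz}{Z(t,z)^2}+o(1),\qquad Z(t,z)=\frac{\tilde Y(t,a+\delta z)-\tilde X(t)}{\delta}.
\]
On the support of $\eta$ we have $1/C\le|Z|\le C$. By (a) and (b), $\dot Z=AZ+O(C_G\la)+o(1)$, so $Z=F(t)z+O(C_G\la)+o(1)$. Since $F(t)z=f\cdot(z+\beta\bar z)$, formula \eqref{eq:G} yields
\[
\overline{S_2}=f^{-2}G(\beta)+O(C_G\la)+o(1).
\]
Taking $\delta$ small enough proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C1}}

Let $\overline{\mathcal U}$ be the closure of $\mathcal U$ in $C(I;C^1(\T^2))\times C(I;\R^2)$. It is a complete metric space, and each of its elements is a solution together with a trajectory. For such a solution, $\nab p=-\nab\Delta^{-1}\operatorname{tr}\big((\nab v)^2\big)$ is continuous, so $v\in C^1(I\times\T^2)$.

For rational $t_0\in(-T,T)$ and an integer $L\ge1$, let $\mathcal Z$ be the set of pairs in $\overline{\mathcal U}$ with $|X^{(m)}(t_0)|\le m!\,L^m$ for all $m\ge1$. By Theorem~\ref{thm:main}(ii), $\mathcal Z$ is closed. If $X$ is analytic on some interval, then the pair lies in one of these countably many sets. By Baire's theorem and a rescaling of time, it suffices to show that each $\mathcal Z$ has empty interior.

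Suppose not. Then there are a smooth pair $(v_0,X_0)$ and $r>0$ such that the open ball $\mathcal B$ of smooth pairs with center $(v_0,X_0)$ and radius $6r$ lies in $\mathcal U\cap\mathcal Z$. By Lemma~\ref{lem:equi}, we can fix $t_1\ne t_0$ such that
\begin{equation}\label{eq:contra}
|S(t_1)-S(t_0)|\le r/4\qquad\text{for every pair in }\mathcal B .
\end{equation}
On $\Sigma$ we have $\Re w^2\ge\frac35|w|^2$. Taking a Taylor polynomial of $e^{-Nw^2}$ with $N$ large, we obtain a polynomial $G$ with
\[
G(0)=1,\qquad |G|\le2\ \text{ on }\Sigma,\qquad|G|\le\tfrac1{10}\ \text{ on }\Sigma\cap\big\{|w|\ge\tfrac12|t_1-t_0|\big\}.
\]

Let $\ell$ be a large integer and let $\la=r/\ell$. We construct pairs $(v_j,X_j)$ for $1\le j\le\ell$ by applying Lemma~\ref{lem:blob} repeatedly, always with the same $G$, $t_0$ and $\la$. In passing from $j$ to $j+1$, we choose $\rho\le\la^2$ so small that $\nab v_0$ and $\nab v_j$ vary by at most $\la^2$ over spatial distances $\rho$.

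We must check that these pairs stay in $\mathcal B$. Put
\[
E_j=\co{\nab v_j-\nab v_0},\qquad E_j'=\sup_t\big|(\nab v_j-\nab v_0)(t,X_j(t))\big| .
\]
As long as $(v_j,X_j)\in\mathcal B$, \eqref{eq:cone} gives $|f^{-2}G(\beta)|\le3$. By (c) and (b), respectively,
\[
E_{j+1}'\le E_j'+3\la+(C_G+1)\la^2,\qquad
E_{j+1}\le\max\big\{E_j+\la^2,\ E_j'+2\la^2+C_G\la\big\}.
\]
For large $\ell$, induction gives $E_j'\le4j\la\le4r$ and
\[
E_j\le4r+(C_G+1)\la+j\la^2\le5r .
\]
By (a), the velocities and the trajectories move by at most $\ell\la^2\le r$ in total. Thus all the pairs lie in $\mathcal B$.

Now let $S_j$ be the strain of the $j$th pair, and sum (c) over the $\ell$ steps. At time $t_0$ we have $f^{-2}G(\beta)=1$ at every step. At time $t_1$ we have $|f^{-2}G(\beta)|\le1/8$ at every step, by \eqref{eq:cone}. Hence
\[
|S_\ell(t_0)-S_0(t_0)|\ge r-C_Gr\la,\qquad|S_\ell(t_1)-S_0(t_1)|\le r/8+C_Gr\la .
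\]
For large $\ell$ these two quantities differ by more than $r/2$. This contradicts \eqref{eq:contra}, applied to $S_0$ and to $S_\ell$. \qed

\section{Concluding Remarks}\label{sec:end}

Together with the classical theory, the results above settle the time regularity of trajectories on the whole scale $L_t^\infty C_*^\alpha$. The optimal class is $C_*^{1/(1-\alpha)}$ for $0<\alpha<1$, and it is Gevrey of order $2$ for $\alpha=1$. For $\alpha>1$, trajectories are analytic.

We have not determined the optimal Gevrey order in the smaller class of Lipschitz or $C^1$ solutions. Theorem~\ref{thm:main} gives order $2$, and Theorem~\ref{thm:C1} excludes order $1$. The construction in Section~\ref{sec:C1} gives no control of the ratios between successive scales, so it does not exclude any intermediate order. Our arguments are also confined to the torus, and we have not treated domains with boundary.

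\end{document}
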